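\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dl}{\,d\lambda}
\newcommand{\dvl}{\,d\vec\lambda}

\begin{document}

\title{Winding for Vector Spins: Rapid Mixing in Every Spin Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wolff's cluster algorithm is the standard method for simulating the ferromagnetic $O(N)$ model. It is known to mix rapidly for Ising spins, but the proof rests on a parity constraint that has no counterpart for general $N$. We extend the winding method of McQuillan and of Huang, Lu and Zhang to vector spins. Winding controls two components of the spins. A Bochner identity, taken along complex null directions of the sphere, controls all the others at once.

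As a result, Wolff's algorithm has an inverse polynomial spectral gap for every $N$, on every graph and at every temperature. The polynomial is in the number of vertices, the total coupling and $N$. We also obtain a polynomial-time sampler and an FPRAS for the partition function. These two results remain true when $N-2$ of the components carry arbitrary external fields and frustrated couplings that are no stronger than the ferromagnetic ones.
\end{abstract}

\section{Introduction}

The ferromagnetic $O(N)$ model places a unit vector $\sigma_v\in\R^N$ at each vertex of a graph. A configuration has weight $\exp(\sum_{uv}J_{uv}\,\sigma_u\cdot\sigma_v)$, where the couplings $J_{uv}\ge0$ include the inverse temperature. The cases $N=1,2,3$ are the Ising, XY and Heisenberg models, and larger $N$ gives the lattice sigma models of field theory. Since 1989 these models have been simulated by Wolff's algorithm~\cite{Wolff}. It picks a random hyperplane, forms clusters of spins lying on the same side of it, and reflects them. Two basic questions are whether this chain always mixes in polynomial time, and whether any polynomial-time sampler exists.

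For $N=1$ both are answered. Jerrum and Sinclair~\cite{JS} gave a fully polynomial-time randomized approximation scheme (FPRAS) using canonical paths on subgraphs with parity constraints. Guo and Jerrum~\cite{GJ} lifted these paths to the random-cluster model. Together with a comparison of Ullrich~\cite{Ullrich}, this proves rapid mixing of the Swendsen--Wang dynamics~\cite{SW}. See~\cite{FGW,FGZ} for extensions and faster samplers.

For general $N$, the mixing results we know of restrict the temperature or the graph. Local dynamics are fast at high temperature~\cite{BB}, and Leake and Li~\cite{LL} recently reached the condition $\|J\|_{\mathrm{op}}<N$. Lower temperatures are understood on the complete graph~\cite{BM} and in one dimension~\cite{COS}. The Lee--Yang theorem has just been extended to all $N$~\cite{LY1,LY2}, but the zero-field model lies on the boundary of its zero-free region. Chen and Liu~\cite{CL} gave an FPRAS for convolutions of log-concave measures on the Boolean cube, with applications to the six-vertex model and to quantum spin-$\frac12$ systems. We know of no way to put the $O(N)$ model with general $N$ in that form.

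Our starting point is winding, introduced by McQuillan~\cite{McQ}. Given two configurations, one pairs up their disagreements at each vertex at random and then switches along the resulting trails. The flow has low congestion if the pairing weights are unchanged by a switch. Huang, Lu and Zhang~\cite{HLZ} showed that for symmetric constraints these weights are the solution of a triangular linear system, and applied this to $b$-matchings and $b$-edge-covers. There are two obstacles to using the method for vector spins. It concerns subgraphs, whereas Wolff's algorithm moves spins. Moreover, the natural expansion of the $O(N)$ model, which has one color for each component, is not windable.

In this paper we overcome both obstacles. For two components we wind directed cycles, whose vertex constraint is windable. We then transfer the flow to the spins by exchanging the two directions of a cycle for two colors. For the other $N-2$ components we prove a Poincar\'e inequality with the sharp constant $1/h$, where $h$ is an auxiliary field. The constant does not depend on the graph, the temperature or $N$. This is the step that makes the argument work in every spin dimension.

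Our first application (Theorem~\ref{thm:wolff}) is that Wolff's algorithm has spectral gap at least $(nNK)^{-C}$ for every $N\ge2$. Here $n$ is the number of vertices, $K=1+\sum J_{uv}$, and $C$ is an absolute constant. The chain therefore mixes in polynomial time from the usual start with independent uniform spins. To our knowledge, no polynomial-time sampler was known for general $N$ on all graphs at all temperatures.

Our second application (Theorem~\ref{thm:fpras}) is a sampler and an FPRAS for a wider class of models. It includes the $O(N)$ ferromagnet with arbitrary site-dependent fields lying in a common subspace of codimension two. An example is the Heisenberg model with fields of both signs along one axis. For Ising spins, fields of both signs make the problem $\#\mathrm{BIS}$-hard~\cite{GoJ}.

Several ingredients have a history. Random pairings were used for Eulerian orientations by Mihail and Winkler~\cite{MW}. Loop expansions of spin systems are developed in~\cite{BFS,LT}, and loop switching for the XY model in~\cite{vEL}. The passage from a Bochner identity to a spectral gap is that of Bakry and \'Emery~\cite{BE}, and it is combined with log-concavity in a discrete setting in~\cite{CL}. Our null directions are a compact analogue of the horospherical coordinates that make hyperbolic sigma models convex~\cite{SZ}.

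We have not optimized $C$, and we do not treat a deterministic initial state. Section~\ref{sec:limits} shows that the gap has to depend polynomially on $K$. It would be interesting to know whether single-site dynamics alone mixes rapidly at all temperatures once $N$ is large enough.

\section{Preliminaries}

\paragraph{Spin Systems.}
Let $(V,E)$ be a simple graph with $n$ vertices and let $N\ge2$. We write a spin as $\sigma_v=(x_v,y_v)\in S^{N-1}$, where $x_v=(\sigma_v^1,\sigma_v^2)$ and $y_v\in\R^{N-2}$. An \emph{easy-plane instance} is given by
\[
H(\sigma)=\sum_{uv\in E}\bigl(J_{uv}\,x_u\cdot x_v+y_u^{\mathsf T}A_{uv}y_v\bigr)+\sum_{v\in V}b_v\cdot y_v ,
\]
where $A_{vu}=A_{uv}^{\mathsf T}$ are real matrices with $\|A_{uv}\|_{\mathrm{op}}\le J_{uv}$, and the $b_v\in\R^{N-2}$ are arbitrary. The \emph{$O(N)$ ferromagnet} is the case $A_{uv}=J_{uv}I$, $b_v=0$. With $d\sigma$ the uniform probability measure, put
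\[
Z=\int e^{H}d\sigma,\qquad d\mu=Z^{-1}e^{H}d\sigma,\qquad K=1+\sum_{uv\in E}J_{uv}+\sum_v|b_v|.
\]
Then $|H|\le K$ and $|\nabla_vH|\le K$, where $\nabla_v$ is the spherical gradient at $v$. Moving each spin by an angle at most $\delta$ changes $H$ by at most $2K\delta$.

A function is \emph{sign-invariant} if it is unchanged when the sign of any one $\sigma_v^1$ or $\sigma_v^2$ is reversed. We write $a\lesssim b$ for $a\le(nNK)^Cb$. The constant $C$ is absolute, except that it may depend on the fixed integers $j,p$ of Section~\ref{sec:xy}.

\paragraph{Cluster Updates.}
A \emph{cluster update with axis $r\in S^{N-1}$} opens each edge $uv$ independently with probability $1-\exp(-2J_{uv}\max\{0,(\sigma_u\cdot r)(\sigma_v\cdot r)\})$. It then applies the reflection $\sigma_v\mapsto\sigma_v-2(\sigma_v\cdot r)r$ to each connected component of the open graph $\omega$, independently with probability $1/2$. We use it with any $r$ for the $O(N)$ ferromagnet, and with $r\in\{e_1,e_2\}$ for easy-plane instances.

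In these cases, given everything except the signs of the $\sigma_v\cdot r$, the signs form an Ising ferromagnet, and the update is its Swendsen--Wang step. Let $\mathcal F_r$ consist of $\omega$ and everything except these signs. Given $\mathcal F_r$, the clusters have independent uniform signs~\cite{ES}, and the update resamples them. So it is reversible and positive semidefinite, with Dirichlet form
\[
\cE_r(f)=\E\,\Var(f\mid\mathcal F_r).
\]
The \emph{multi-cluster Wolff algorithm} performs this update with a uniformly random axis. The \emph{single-cluster} version instead reflects just the cluster of a uniformly random vertex. We make that version lazy by holding with probability $1/2$.

\paragraph{Windable Functions.}
We need the following notion from~\cite{McQ,HLZ} only for even arity.

\begin{definition}
A function $B:\{0,1\}^{2k}\to\R_{\ge0}$ has a \emph{2-decomposition} if $B(z)=\sum_PD(z,P)$, where $P$ ranges over the pairings of the coordinates, $D\ge0$, and $D(z,P)$ is unchanged when both coordinates of a pair of $P$ are flipped.
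\end{definition}

A constraint is \emph{windable} when $G(z)G(\bar z)$ has a 2-decomposition for each of its pinnings $G$. For symmetric $B$ it is shown in~\cite{HLZ} that $D(z,P)$ can be taken to be $D_j$, where $j$ counts the pairs with unequal values, and that $D_0,\dots,D_k$ solve a triangular linear system. For the indicator of $|z|=k$, the solution is
\begin{equation}\label{eq:sol}
D_0=\dots=D_{k-1}=0,\qquad D_k=1/k!\,.
\end{equation}

\paragraph{Known Results.}
The first result is essentially due to Guo and Jerrum~\cite{GJ} and Ullrich~\cite{Ullrich}. We need it uniformly in the couplings, so a proof is included in the appendix.

\begin{theorem}\label{thm:ising}
Consider a zero-field Ising ferromagnet with $n$ vertices, $m$ edges and arbitrary couplings, and let $\omega$ be the open graph of a Swendsen--Wang step in equilibrium. Every function $g$ of the spins satisfies $\Var\,g\le(1+m+m^2n^4)\,\E\,\Var(g\mid\omega)$.
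\end{theorem}

The second is the Lee--Yang theorem for two components. It is usually stated for fields with $\operatorname{Re}h^1>|\operatorname{Im}h^2|$. We substitute $h^1=z+w$ and $h^2=i(z-w)$.

\begin{theorem}[{\cite[Section 4]{LS}}; see also \cite{Dunlop}]\label{thm:ly}
If all $J_{uv}\ge0$ and all $z_v,w_v$ have positive real part, then
\[
\Theta(z,w)=\int\exp\Bigl(\sum_{uv\in E}J_{uv}\cos(\theta_u-\theta_v)+\sum_v\bigl(z_ve^{i\theta_v}+w_ve^{-i\theta_v}\bigr)\Bigr)d\theta\ne0 .
\]
\end{theorem}

\section{Winding for Two Components}\label{sec:xy}

In this section $N=2$ and $\sigma_v=(\cos\theta_v,\sin\theta_v)$. We fix a smooth sign-invariant $f$ and write $\cD=\E_\mu|\nabla f|^2$. Our aim is the following theorem.

\begin{theorem}\label{thm:xy}
$\Var_\mu f\lesssim\cD$.
\end{theorem}

\subsection{Two Expansions}

A \emph{link} is a pair $\ell=(e,s)\in E\times[0,1]$, viewed as a copy of $e$ with label $s$. Give links the measure $d\ell=J_e\,ds$, and define a measure on finite sets of links by
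\[
\int G\dl=\sum_{k\ge0}\frac1{k!}\int G(\{\ell_1,\dots,\ell_k\})\,d\ell_1\cdots d\ell_k .
\]
Define $\vec\lambda$ in the same way from \emph{directed} links, giving each direction of $e$ the weight $J_e/2$. Put $[X]=1+|X|$. Directly from the definition, both measures satisfy, for $G\ge0$,
\begin{align}
\int\sum_{\ell\in X}G(X-\ell)\dl(X)&\le K\int G\dl,\label{eq:mecke}\\
\int\sum_{X\subseteq U}G(X,U\setminus X)\dl(U)&=\iint G(X,X')\dl(X)\dl(X').\label{eq:split}
\end{align}

\paragraph{Directed Links.}
A set $X$ of directed links is \emph{balanced} if $\mathrm{in}_v=\mathrm{out}_v$ for all $v$. It is \emph{nearly balanced} if $\sum_v|\mathrm{in}_v-\mathrm{out}_v|\le2$, which includes the balanced case. We have
\[
e^{tH}=\int t^{|X|}\prod_ve^{i(\mathrm{out}_v-\mathrm{in}_v)\theta_v}\dvl(X).
\]
Take Fourier coefficients, differentiate at $t=1$, and use $|H|\le K$. This shows that the balanced sets have mass $Z$, and that for fixed $p$,
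\begin{equation}\label{eq:near}
\int_{X\text{ nearly balanced}}[X]^p\dvl\lesssim Z .
\end{equation}

\paragraph{Colored Links.}
Let $c$ color an undirected set $X$ with the colors $1$ and $2$. Let $k_v^i$ be the degree of $v$ in color $i$, and let $d_v=k_v^1+k_v^2$. Write $\mathrm{odd}(c)$ for the number of pairs $(v,i)$ with $k_v^i$ odd. Define $\varphi_v\in[0,\pi/2]$ by $\cos\varphi_v=|\sigma_v^1|$, so that $f$ is a function of $\varphi$. Let $\nu_c$ be the law of $\varphi$ with density proportional to $\prod_v(\cos\varphi_v)^{k_v^1}(\sin\varphi_v)^{k_v^2}$. Its normalizing constant relative to the uniform law is
\begin{equation}\label{eq:beta}
\beta(c)=\prod_v\frac{\Gamma(\frac{k_v^1+1}2)\,\Gamma(\frac{k_v^2+1}2)}{\pi\,\Gamma(1+d_v/2)} .
\end{equation}
Here the expansion is
\[
e^{tH}=\int t^{|X|}\sum_c\prod_v(\sigma_v^1)^{k_v^1}(\sigma_v^2)^{k_v^2}\dl(X).
\]
Averaging over the $2n$ signs shows that the colorings with $\mathrm{odd}(c)=0$, weighted by $\beta(c)\dl/Z$, form a probability measure. The corresponding mixture of the $\nu_c$ is the law of $\varphi$ under $\mu$.

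Next, multiply by the product of a prescribed set of signs before averaging. This selects the colorings that are odd exactly on that set. The $q$-th derivative at $t=1$ is then at most $K^q$ times the sign average of $e^H$. Hence, for fixed $j$ and $p$,
\begin{equation}\label{eq:dom}
\int\sum_{\mathrm{odd}(c)\le j}[X]^p\beta(c)\,\nu_c(|\nabla f|^2)\dl\lesssim Z\cD .
\end{equation}
Each factor of $\nu_c$ is a Jacobi weight, with spectral gap $2(d_v+2)\ge4$. By tensorization,
\begin{equation}\label{eq:jacobi}
\Var_{\nu_c}f\le\tfrac14\nu_c(|\nabla f|^2).
\end{equation}
We put
\[
F(c)=\nu_c(f),\qquad\Delta(c)=\sum_{\ell\in X}\bigl(F(c)-F(c-\ell)\bigr)^2 .
\]

\paragraph{Wirings.}
A \emph{wiring} $M$ of a directed set $X$ is a collection of disjoint pairs, each made of a head and a tail at the same vertex. It partitions $X$ into directed trails. Let $o(M)$ be the number of open trails, which is also the number of unpaired heads. A wiring is \emph{full} if no pair can be added to it.

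Let $\E_M$ denote expectation when the trails receive independent uniform colors, and let $c^T$ be $c$ with the colors on the trail $T$ exchanged. Define
\begin{gather*}
\Psi(X,M)=\E_MF(c),\qquad R(X,M)=\E_M\Bigl[\Delta(c)+\sum_T\bigl(F(c^T)-F(c)\bigr)^2\Bigr],\\
\gamma(X)=\prod_v\frac1{\Gamma(1+d_v/2)},\qquad Q(X)=\gamma(X)\sum_{o(M)\le3}R(X,M).
\end{gather*}
Finally, let $\Phi(X)$ be the average of $\Psi(X,M)$ over the full wirings $M$.

\subsection{The Canonical Paths}

Theorem~\ref{thm:xy} follows from three lemmas.

\begin{lemma}\label{lem:wind}
For every balanced set $U$,
\[
\sum_{X\subseteq U\text{ balanced}}\bigl(\Phi(X)-\Phi(U\setminus X)\bigr)^2\le32[U]^5\sum_{(Y,\ell)}\bigl(\Phi(Y)-\Phi(Y-\ell)\bigr)^2,
\]
where the last sum is over $\ell\in Y\subseteq U$ with both $Y$ and $Y-\ell$ nearly balanced.
\end{lemma}

\begin{lemma}\label{lem:lift}
Draw a balanced $X$ from $\vec\lambda/Z$, then a uniform full wiring, then uniform colors for its trails. The resulting undirected colored set has law $\beta(c)\dl/Z$ on $\{\mathrm{odd}(c)=0\}$. Moreover, $\int[X]^pQ(X)\dvl\lesssim Z\cD$ for fixed $p$.
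\end{lemma}

\begin{lemma}\label{lem:local}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item If $X$ is balanced, then $\Var(F(c)\mid X)\le C[X]^2Q(X)$ in the experiment of Lemma~\ref{lem:lift}.
\item If $X$ and $X-\ell$ are nearly balanced, then $(\Phi(X)-\Phi(X-\ell))^2\le C(Q(X)+Q(X-\ell))$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:xy}]
By the first part of Lemma~\ref{lem:lift},
\[
\Var_\mu f=\E\,\Var_{\nu_c}f+\E\,\Var(F(c)\mid X)+\Var\,\Phi(X).
\]
The first term is at most $\cD/4$ by \eqref{eq:jacobi}. The second is $\lesssim\cD$ by Lemmas~\ref{lem:lift} and~\ref{lem:local}. By \eqref{eq:split}, $2Z^2\Var\,\Phi$ is the integral over balanced $U$ of the left side in Lemma~\ref{lem:wind}. On the right side of that lemma, $U\setminus Y$ is nearly balanced and $[U]\le[Y][U\setminus Y]$. Applying \eqref{eq:split} again, then \eqref{eq:near} and Lemma~\ref{lem:local}, we get
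\[
Z^2\Var\,\Phi\lesssim Z\int[Y]^5\sum_{\ell\in Y}\bigl(Q(Y)+Q(Y-\ell)\bigr)\dvl(Y).
\]
This is $\lesssim Z^2\cD$ by \eqref{eq:mecke} and Lemma~\ref{lem:lift}.
\end{proof}

We first prove Lemma~\ref{lem:wind}.

\begin{proof}[Proof of Lemma~\ref{lem:wind}]
Suppose $U$ has $2k_v$ link ends at $v$. Relative to $X\subseteq U$, give the value $1$ to the heads of links in $X$ and to the tails of links outside $X$. Give all other ends the value $0$. The number of ones at $v$ is $k_v+\mathrm{in}_v(X)-\mathrm{out}_v(X)$. So balance is exactly the constraint whose 2-decomposition is \eqref{eq:sol}.

A pairing $P$ of all the ends, each pair lying at one vertex, splits $U$ into closed trails, with directions ignored. For each $P$, fix an order of the links that runs around these trails one after another. Call a pair \emph{bad} if its two values are equal. For balanced $X$, give weight $\prod_v1/k_v!$ to each $P$ with no bad pair, as in \eqref{eq:sol}. These weights sum to one. Move from $X$ to $U\setminus X$ by toggling the links in the order fixed for $P$.

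Toggling a link flips the values of its two ends. At any time, only the pair at the start of the current trail and the pair just reached can be bad. Each bad pair changes the number of ones at its vertex by one. Hence every set on the path is nearly balanced.

Now fix a step that toggles $\ell$ from the set $Y$. Given $P$, we know which links precede $\ell$, so we can recover $X$. The pairing $P$ has at most two bad pairs relative to $Y$. There are at most $(1+4|U|^2)^2$ choices for them, and at most $\prod_vk_v!$ choices for the other pairs. So the total weight through this step is at most $(1+4|U|^2)^2$. Each path has length $|U|$ and each step can be taken in two directions. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Properties of Wirings}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
\emph{Adding a link.} Let $c^+$ be obtained from $(X,c)$ by adding a link $uv$, say of color $1$. Then $d\nu_{c^+}/d\nu_c$ is proportional to $\cos\varphi_u\cos\varphi_v$. We have
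\[
\frac{\nu_c(\cos^2\varphi_u)}{\nu_c(\cos\varphi_u)^2}\le\frac1{\nu_c(\cos^2\varphi_u)}=\frac{d_u+2}{k_u^1+1}\le2[X].
\]
So this density has second moment at most $4[X]^2$. Cauchy--Schwarz and \eqref{eq:jacobi} give $(F(c^+)-F(c))^2\le[X]^2\nu_c(|\nabla f|^2)$. Also $\beta(c^+)\le\beta(c)$ and $\mathrm{odd}(c)\le\mathrm{odd}(c^+)+2$. Thus \eqref{eq:mecke} and \eqref{eq:dom} give, for fixed $j,p$,
\begin{equation}\label{eq:delta}
\int\sum_{\mathrm{odd}(c)\le j}[X]^p\beta(c)\Delta(c)\dl\lesssim Z\cD .
\end{equation}

\emph{Exchanging directions for colors.} Fix an undirected colored set $(X,c)$. Let $w_j(c)$ count the partial pairings of its ends that leave at most $2j$ ends unpaired, where paired ends must share a vertex and a color. Such a pairing with $t$ trails is a wiring for exactly $2^t$ choices of directions, and for each of them $c$ has probability $2^{-t}$. Therefore, for any $G\ge0$,
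\begin{equation}\label{eq:exchange}
\int\gamma(X)\sum_{o(M)\le j}\E_MG(c)\dvl=\int\sum_c2^{-|X|}\gamma(X)\,w_j(c)\,G(c)\dl .
\end{equation}
We have $w_j(c)=0$ unless $\mathrm{odd}(c)\le2j$. Choosing the unpaired ends first gives
\[
w_j(c)\le(2|X|+1)^{2j}\prod_{v,i}\bigl(2\lfloor k_v^i/2\rfloor-1\bigr)!!\,,
\]
with equality if $j=\mathrm{odd}(c)=0$. The number $(2\lfloor k/2\rfloor-1)!!$ equals $2^{k/2}\Gamma(\frac{k+1}2)/\sqrt\pi$ for even $k$, and is at most twice that for odd $k$. Since $\sum_vd_v=2|X|$, formula \eqref{eq:beta} yields
\[
2^{-|X|}\gamma(X)\,w_j(c)\le4^j(2|X|+1)^{2j}\beta(c),
\]
again with equality if $j=\mathrm{odd}(c)=0$. Only balanced sets have wirings with $o(M)=0$. These are their full wirings, and there are $1/\gamma(X)$ of them. So the case $j=0$ of \eqref{eq:exchange} is the first assertion of the lemma. For general $j$, we obtain from \eqref{eq:delta} that
\begin{equation}\label{eq:delta2}
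\int[X]^p\gamma(X)\sum_{o(M)\le j}\E_M\Delta(c)\dvl\lesssim Z\cD .
\end{equation}

\emph{Recoloring a trail.} List the links of a trail $T$ of $M$ in order as $\ell_1,\dots,\ell_s$. Let $c_i$ be $c$ with the first $i$ of them recolored. Since $c_i-\ell_i=c_{i-1}-\ell_i$,
\[
\bigl(F(c^T)-F(c)\bigr)^2\le4s\sum_{i=0}^s\Delta(c_i).
\]
Let $M_0=M$. For $i\ge1$, let $M_i$ be $M$ without the pair before $\ell_1$ and the pair after $\ell_i$, where these exist. The map $c\mapsto c_i$ is injective, $c_i$ is constant on the trails of $M_i$, and $M_i$ has at most two more trails than $M$. So $\E_M\Delta(c_i)\le4\E_{M_i}\Delta(c)$, and
\[
R(X,M)\le33[X]^2\sum_{M'\subseteq M,\ |M\setminus M'|\le2}\E_{M'}\Delta(c).
\]
If $o(M)\le3$ then $o(M')\le5$, and such an $M'$ is contained in only a bounded number of wirings. The second assertion now follows from \eqref{eq:delta2} with $j=5$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
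Suppose $M'$ is $M$ with one pair removed. If the pair lies on a closed trail, then $\Psi(X,M')=\Psi(X,M)$. Otherwise an open trail splits into two trails $T,T'$, and
\[
\Psi(X,M')-\Psi(X,M)=\tfrac12\E_M[F(c^T)-F(c)].
\]
The quantity $(F(c^T)-F(c))^2$ is invariant under $c\mapsto c^T$, so it has the same mean under $\E_M$ and $\E_{M'}$. In both cases $(\Psi(X,M')-\Psi(X,M))^2\le R(X,M')$.

Let $S(X,M)$ be the sum of $R(X,M')$ over all $M'\subseteq M$ with $|M\setminus M'|\le2$. For each such $M'$ it follows that
\begin{equation}\label{eq:cut}
\bigl(\Psi(X,M')-\Psi(X,M)\bigr)^2\le2S(X,M).
\end{equation}
Let $X$ be nearly balanced and let $M$ be a uniform full wiring. Then $o(M)\le1$. A vertex of degree $d$ has $\lceil d/2\rceil!\ge\Gamma(1+d/2)$ full wirings, so each $M$ has probability at most $\gamma(X)$. A wiring with $o(M')\le3$ lies in at most six full ones. Hence
\begin{equation}\label{eq:S}
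\E\,S(X,M)\le6Q(X).
\end{equation}

For part 1, the Efron--Stein inequality gives $\Var(F(c)\mid X,M)\le R(X,M)$. The wiring is uniform on a product of symmetric groups. The Poincar\'e inequality for transpositions~\cite{DS} gives
\[
\Var(\Psi(X,M)\mid X)\le\sum_\tau\E\bigl(\Psi(X,M^\tau)-\Psi(X,M)\bigr)^2,
\]
where $\tau$ exchanges two heads at one vertex. There are at most $|X|^2$ choices of $\tau$. The wirings $M$ and $M^\tau$ agree after two pairs are removed from each. Now apply \eqref{eq:cut} and \eqref{eq:S}.

For part 2, take a uniform full wiring $M$ of $X$ and remove the pairs involving $\ell$, obtaining $M'$. Regard $M'$ as a wiring of $X-\ell$, and extend it uniformly to a full wiring $M^-$ of $X-\ell$. This adds at most two pairs. The law of $M^-$ is invariant under permuting the heads, or the tails, at any vertex. So $M^-$ is uniform. Since $\ell$ is a trail by itself in $(X,M')$,
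\[
\bigl(\Psi(X,M')-\Psi(X-\ell,M')\bigr)^2\le\E_{M'}\Delta(c)\le S(X,M).
\]
With \eqref{eq:cut}, this gives $(\Psi(X,M)-\Psi(X-\ell,M^-))^2\le9S(X,M)+6S(X-\ell,M^-)$. Jensen's inequality and \eqref{eq:S} complete the proof.
\end{proof}

\section{The Transverse Components}\label{sec:transverse}

In this section we pass from two components to arbitrarily many. Let $N\ge3$ and fix an easy-plane instance. For $h>0$, let $\mu_h$ be the Gibbs measure of $H_h=H+h\sum_v\sigma_v^1$. Write
\[
\psi_v=\sigma_v^1+i\sigma_v^2=\rho_ve^{i\theta_v},\qquad m_v(y)=\E_{\mu_h}[\psi_v\mid y].
\]
Given $y$, the angles form an XY ferromagnet with couplings $J_{uv}\rho_u\rho_v$ and fields $h\rho_v$. We write $\partial_v$ for the Euclidean gradient in $y_v$. A smooth function of $y$ is understood to be smooth up to the boundary of the product of unit balls.

\begin{theorem}\label{thm:transverse}
For every smooth function $f$ of $y$,
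\[
\Var_{\mu_h}f\le\frac1h\sum_v\E_{\mu_h}\bigl[m_v|\partial_vf|^2\bigr].
\]
\end{theorem}

Until this theorem is proved, all expectations are under $\mu_h$. We need two facts about the conditional law. The squares below are squares of complex numbers, not of their moduli.

\begin{lemma}\label{lem:cond}
The following statements hold.
\begin{enumerate}
\item $\E[\psi_u\psi_v\mid y]\ge0$ for all $u,v$. Also $m_v=\rho_v^2p_v(y)$, where $p_v$ is smooth and strictly positive. If $h\le1$, then $p_v\le K/2$.
\item If $T=a_0(y)+\sum_va_v(y)\psi_v$ with real coefficients, then $\E[T^2\mid y]\le\E[T\mid y]^2$ almost surely, and both sides are real.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $x_u\cdot x_v=\frac12(\psi_u\bar\psi_v+\bar\psi_u\psi_v)$ and $\sigma_v^1=\frac12(\psi_v+\bar\psi_v)$. So the factor of $e^{H_h}$ that depends on $x$ is an entire power series in $\psi,\bar\psi$ with nonnegative coefficients. Averaging over the angles keeps the monomials in the $\rho_v^2=1-|y_v|^2$. This proves $\E[\psi_u\psi_v\mid y]\ge0$. It also expresses $m_v/\rho_v^2$ as a ratio of two entire series in the $\rho_u^2$, with nonnegative coefficients and constant terms $h/2$ and $1$.

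For $h\le1$, given $y$ and all other angles, $\theta_v$ feels a field of strength $s\le\rho_vK$. The mean of $e^{i\theta_v}$ then has modulus $I_1(s)/I_0(s)\le s/2$, where $I_0,I_1$ are the modified Bessel functions. Thus $m_v\le\rho_v^2K/2$.

For part 2, fix $y$ with all $\rho_v>0$, and let $G(t)=\E[\exp(t\sum_va_v\psi_v)\mid y]$. This is a positive multiple of the function $\Theta(z,w)$ for the conditional couplings, evaluated at
\[
z_v=\rho_v(h/2+ta_v),\qquad w_v=\rho_vh/2 .
\]
If $t$ is not real, choose $\zeta$ with $|\zeta|=1$, $\operatorname{Re}\zeta>0$ and $\zeta t$ purely imaginary. Rotating all angles gives $\Theta(z,w)=\Theta(\zeta z,\bar\zeta w)$, which is nonzero by Theorem~\ref{thm:ly}. So $G$ is an entire function of exponential type whose zeros $t_j$ are all real. It is real on the real axis, by the symmetry $\theta\mapsto-\theta$. Hadamard's factorization gives
\[
\E[T^2\mid y]-\E[T\mid y]^2=(\log G)''(0)=-\sum_jt_j^{-2}\le0.\qedhere
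\]
\end{proof}

\subsection{A Bochner Identity}

Let $\Omega_v^{jk}=\sigma_v^j\,\partial/\partial\sigma_v^k-\sigma_v^k\,\partial/\partial\sigma_v^j$ be the rotation fields on the sphere at $v$. Index the coordinates of $y_v$ by $k=3,\dots,N$. For $\alpha=(v,k)$ put
\[
L_\alpha=\Omega_v^{1k}+i\,\Omega_v^{2k}.
\]
This complex vector field is divergence-free, acts only at $v$, and satisfies
\begin{equation}\label{eq:L}
L_{v,k}\,y_v^l=\mathbf 1_{k=l}\,\psi_v,\qquad L_{v,k}\,\psi_v=0,\qquad L_{v,k}\,\bar\psi_v=-2y_v^k .
\end{equation}
Checking on these coordinates shows that all the $L_\alpha$ commute.

For a smooth real function $f$ of $y$, set $g_{v,k}=\partial f/\partial y_v^k$ and $g_v=\partial_vf$. Define
\[
T=\sum_\alpha\bigl(L_\alpha g_\alpha+g_\alpha L_\alpha H_h\bigr),\qquad\cL f=-\E[T\mid y].
\]

\begin{lemma}\label{lem:bochner}
For smooth real functions $\phi,f$ of $y$,
\[
\E[\phi\,\cL f]=\sum_v\E[m_v\,\partial_v\phi\cdot\partial_vf]\qquad\text{and}\qquad\E[(\cL f)^2]\ge h\,\E[f\,\cL f].
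\]
\end{lemma}

\begin{proof}
For smooth complex functions $\phi,\chi$ of $\sigma$, integration by parts gives
\begin{equation}\label{eq:ibp}
\E[\phi\,(L_\alpha\chi+\chi L_\alpha H_h)]=-\E[\chi\,L_\alpha\phi].
\end{equation}
Hence $\E[\phi T]=-\sum_\alpha\E[g_\alpha L_\alpha\phi]$. If $\phi$ is a function of $y$, then $L_{v,k}\phi=\psi_v\,\partial\phi/\partial y_v^k$, and the first claim follows.

Now take $\phi=T$. Since the fields commute,
\[
L_\beta T=\sum_\alpha\bigl(L_\alpha(L_\beta g_\alpha)+(L_\beta g_\alpha)L_\alpha H_h+g_\alpha L_\beta L_\alpha H_h\bigr).
\]
A second use of \eqref{eq:ibp} gives
\begin{equation}\label{eq:bochner}
\E[T^2]=\sum_{\alpha,\beta}\E[(L_\alpha g_\beta)(L_\beta g_\alpha)]-\sum_{\alpha,\beta}\E[g_\alpha g_\beta\,L_\beta L_\alpha H_h].
\end{equation}
For $\alpha=(u,k)$ and $\beta=(v,l)$, we have $(L_\alpha g_\beta)(L_\beta g_\alpha)=\psi_u\psi_v(\partial^2f/\partial y_u^k\partial y_v^l)^2$. By Lemma~\ref{lem:cond}, its expectation is nonnegative. For the second sum, \eqref{eq:L} gives
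\begin{equation}\label{eq:LH}
L_{u,k}H_h=\sum_{v:\,uv\in E}\bigl((A_{uv}y_v)^k\,\psi_u-J_{uv}\,y_u^k\,\psi_v\bigr)+b_u^k\,\psi_u-h\,y_u^k .
\end{equation}
Every $L_\beta$ annihilates every $\psi_v$, so differentiating once more gives
\[
-\sum_{\alpha,\beta}g_\alpha g_\beta\,L_\beta L_\alpha H_h
=\sum_{uv\in E}\psi_u\psi_v\bigl(J_{uv}|g_u|^2+J_{uv}|g_v|^2-2g_u^{\mathsf T}A_{uv}g_v\bigr)+h\sum_u\psi_u|g_u|^2 .
\]
Each bracket is a function of $y$, and is nonnegative because $\|A_{uv}\|_{\mathrm{op}}\le J_{uv}$. Conditioning on $y$ in \eqref{eq:bochner}, we conclude that
\[
\E[T^2]\ge h\sum_u\E[m_u|g_u|^2]=h\,\E[f\,\cL f].
\]
Finally, \eqref{eq:L} and \eqref{eq:LH} show that $T$ has the form in part 2 of Lemma~\ref{lem:cond}. Therefore $\E[T^2]\le\E[(\cL f)^2]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transverse}]
It remains to check that $\cL$ has a complete system of smooth eigenfunctions. We do this on the closed manifold $(S^{N-1})^V$, which avoids boundary conditions.

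Let $W(y)$ be the average of $e^{H_h}/\int e^{H_h}d\sigma$ over the torus that rotates each $\theta_v$. It is smooth and positive, and $y$ has the same law under $W\,d\sigma$ as under $\mu_h$. For functions of $y$,
\begin{equation}\label{eq:rot}
\sum_{j\le2<k}(\Omega_v^{jk}\phi)(\Omega_v^{jk}f)=\rho_v^2\,\partial_v\phi\cdot\partial_vf .
\end{equation}
Consider the operator
\[
\widetilde\cL f=-W^{-1}\sum_v\sum_{j\le2<k}\Omega_v^{jk}\bigl(Wp_v\,\Omega_v^{jk}f\bigr).
\]
It is symmetric and nonnegative in $L^2(W\,d\sigma)$, and it commutes with the torus. By \eqref{eq:rot} and Lemma~\ref{lem:bochner}, it agrees with $\cL$ on smooth functions of $y$.

The $p_v$ are strictly positive, and the fields $\Omega_v^{jk}$ with $j\le2<k$ generate the Lie algebra $\mathfrak{so}(N)$ at each vertex. By H\"ormander's subelliptic estimate~\cite{Hor}, $\widetilde\cL$ has discrete spectrum and an orthonormal basis of smooth eigenfunctions. Its kernel consists of the constants. Since it commutes with the torus, the torus-invariant functions also have such a basis.

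By Schwarz's theorem~\cite{Schwarz}, a smooth function invariant under a linear action of a compact group is a smooth function of the generating polynomial invariants. Here these are the $y_v$ and $\rho_v^2=1-|y_v|^2$. So the invariant eigenfunctions are smooth functions of $y$. Lemma~\ref{lem:bochner} applies to them and gives $\kappa^2\ge h\kappa$ for each eigenvalue $\kappa$. Every nonzero eigenvalue is therefore at least $h$, which is the theorem.
\end{proof}

\subsection{All Components Together}

Combining Theorems~\ref{thm:xy} and~\ref{thm:transverse} gives the inequality on which both applications rest.

\begin{theorem}\label{thm:main}
For every $N\ge2$, every easy-plane instance and every smooth sign-invariant $f$, we have $\Var_\mu f\lesssim\E_\mu|\nabla f|^2$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:xy} we may assume $N\ge3$. Applying that theorem conditionally on $y$ gives
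\begin{equation}\label{eq:condxy}
\E_\mu\Var_\mu(f\mid y)\lesssim\E_\mu|\nabla f|^2 .
\end{equation}
The function $\bar f=\E_\mu[f\mid y]$ can be written as
\[
\bar f(\sigma)=\frac{\int f(t\sigma)e^{H(t\sigma)}dt}{\int e^{H(t\sigma)}dt},
\]
with $t$ ranging over the torus. It is smooth and torus-invariant, hence a smooth function of $y$. Its derivative in a unit direction at $v$ is the conditional mean of a derivative of $f$, plus the conditional covariance of $f$ with a derivative of $H$. The torus acts by isometries, so
\begin{equation}\label{eq:gradbar}
|\nabla_v\bar f|^2\le2\,\E_\mu[|\nabla_vf|^2\mid y]+2K^2\,\Var_\mu(f\mid y).
\end{equation}
Take $h=1/n$, so that $e^{-2}\le d\mu_h/d\mu\le e^2$. By Lemma~\ref{lem:cond} and \eqref{eq:rot}, $m_v|\partial_v\bar f|^2\le\frac K2|\nabla_v\bar f|^2$. Theorem~\ref{thm:transverse} then gives
\[
\Var_\mu\bar f\le e^2\,\Var_{\mu_h}\bar f\le\tfrac12e^4nK\,\E_\mu|\nabla\bar f|^2 .
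\]
Now use \eqref{eq:gradbar}, \eqref{eq:condxy} and $\Var_\mu f=\E_\mu\Var_\mu(f\mid y)+\Var_\mu\bar f$.
\end{proof}

\section{Mixing of Wolff's Algorithm}

\begin{theorem}\label{thm:wolff}
There is an absolute constant $C$ such that, for every $N\ge2$ and every $O(N)$ ferromagnet, both versions of Wolff's algorithm have spectral gap at least $(nNK)^{-C}$. Started from independent uniform spins, they are within total variation distance $\varepsilon$ of $\mu$ after $(nNK)^{C}(K+\log(1/\varepsilon))$ steps, rounded up.
\end{theorem}

Put $\delta=1/(2NK)$. Draw $\sigma\sim\mu$ and a uniform axis $r$. Let $\sigma^{v,r}$ be $\sigma$ with only the spin at $v$ reflected, and let $\vartheta$ be the angle through which that spin moves. Define
\[
\cR_v(f)=\E\bigl[\mathbf 1_{\vartheta\le\delta}\,(f(\sigma^{v,r})-f(\sigma))^2\bigr].
\]
The theorem reduces to the next two lemmas.

\begin{lemma}\label{lem:moves}
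For every easy-plane instance and every $f\in L^2(\mu)$,
\[
\Var_\mu f\lesssim\cE_{e_1}(f)+\cE_{e_2}(f)+\sum_v\cR_v(f).
\]
\end{lemma}

\begin{lemma}\label{lem:compare}
For the $O(N)$ ferromagnet, let $\cE=\E_r\,\cE_r$ be the Dirichlet form of the multi-cluster algorithm. Then $\cR_v\le4e\,\cE$. The lazy single-cluster algorithm has Dirichlet form at least $\cE/n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:moves}]
Let $\tilde f$ be the conditional expectation of $f$ given all $|\sigma_v^1|$, $|\sigma_v^2|$ and $y_v$. Under this conditioning, the two families of signs are independent Ising ferromagnets. The Efron--Stein inequality and Theorem~\ref{thm:ising} give, in $L^2(\mu)$,
\begin{equation}\label{eq:signs}
\|f-\tilde f\|^2\lesssim\cE_{e_1}(f)+\cE_{e_2}(f).
\end{equation}

We next smooth $\tilde f$. Fix a smooth probability density $q=\chi^2\le4$, with $\chi$ smooth and supported in $[1/2,1]$. Let $\kappa$ be the kernel that moves a point of the sphere in a uniform direction through the angle $\vartheta=\delta s$, where $s$ has density $q$. Relative to the uniform measure, $\kappa$ has a smooth symmetric density proportional to $q(\vartheta/\delta)/\sin^{N-2}\vartheta$. Its Fisher information $\E|\nabla\log\kappa|^2$ is therefore $O(N^2/\delta^2)$.

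A uniformly random reflection also moves a point in a uniform direction. Its angle satisfies $\sin(\vartheta/2)=|\sigma_v\cdot r|$, and so has density proportional to $\cos^{N-2}(\vartheta/2)$ on $[0,\pi]$. This density is at least $1/4$ on $[0,\delta]$. Thus $\kappa$ is at most $16/\delta$ times the reflection kernel restricted to $\vartheta\le\delta$.

Obtain $\sigma'$ from $\sigma\sim\mu$ by moving all spins independently with $\kappa$, and put $\cS(g)=\E(g(\sigma')-g(\sigma))^2$. Since $2K\delta\le1$, moving any subset of the spins produces a law that is at most $e\mu$. It follows that $\cS(g)\le2(1+e)\|g\|^2$. Moving the spins one at a time also gives
\begin{equation}\label{eq:telescope}
\cS(f)\le\frac{16en}\delta\sum_v\cR_v(f).
\end{equation}

The function $u(\sigma)=\E[\tilde f(\sigma')\mid\sigma]$ is smooth. It is sign-invariant, because $\kappa$ commutes with reflections. By Jensen's inequality, $\|u-\tilde f\|^2\le\cS(\tilde f)$. Since $\nabla\log\kappa$ has mean zero,
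\[
\nabla_vu(\sigma)=\E\bigl[(\tilde f(\sigma')-\tilde f(\sigma))\,\nabla_v\log\kappa(\sigma_v,\sigma_v')\bigm|\sigma\bigr].
\]
Cauchy--Schwarz gives $\E_\mu|\nabla u|^2\lesssim\cS(\tilde f)$. Theorem~\ref{thm:main}, applied to $u$, now yields
\[
\Var_\mu f\lesssim\|f-\tilde f\|^2+\cS(\tilde f)\lesssim\|f-\tilde f\|^2+\cS(f).
\]
We conclude by \eqref{eq:signs} and \eqref{eq:telescope}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Given $r$ and $\mathcal F_r$, the configuration is uniform on a cube with one coordinate for each cluster. Let $D_Bf$ be the change in $f$ when the cluster $B$ is reflected. On this cube,
\[
\tfrac14\max_B\E(D_Bf)^2\le\Var f\le\tfrac14\sum_B\E(D_Bf)^2 .
\]
Given $\sigma$ and $r$ with $\vartheta\le\delta$, the vertex $v$ is isolated in $\omega$ with probability at least $\exp(-2K|\sigma_v\cdot r|)\ge e^{-K\delta}\ge1/e$. So the left inequality, with $B=\{v\}$, gives $\cR_v\le4e\,\cE$. The lazy single-cluster chain has Dirichlet form $\frac14\E\sum_B\frac{|B|}n(D_Bf)^2$. By the right inequality, this is at least $\cE(f)/n$.
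\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wolff}]
The $O(N)$ ferromagnet is an easy-plane instance in every orthonormal frame, and $\cR_v$ does not depend on the frame. Average Lemma~\ref{lem:moves} over a uniformly random frame, and then apply Lemma~\ref{lem:compare}. This gives $\Var_\mu f\lesssim\cE(f)$, and hence both bounds on the gap. Both chains are positive semidefinite, and the uniform law has density at most $e^{2K}$ relative to $\mu$. So the total variation distance after $t$ steps is at most $e^K(1-\mathrm{gap})^t$.
\end{proof}

\section{Partition Functions with Fields and Frustration}

In this section the input is an easy-plane instance with rational entries. The running time is polynomial in the value of $K$. In particular, it is polynomial in the size of the graph at every fixed temperature and field strength.

\begin{theorem}\label{thm:fpras}
There is a randomized algorithm that, given an easy-plane instance and $\varepsilon\in(0,1)$, approximates $Z$ within a factor $1\pm\varepsilon$ with probability at least $3/4$. Its running time is polynomial in the input length, $N$, $K$ and $1/\varepsilon$. One can also output a configuration that, under a suitable coupling, is within distance $\varepsilon$ of a sample from $\mu$ with probability at least $1-\varepsilon$. This takes time polynomial in the input length, $N$, $K$ and $\log(1/\varepsilon)$.
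\end{theorem}

\begin{proof}
Consider the chain that makes one of three moves, each with probability $1/3$. The first two are the cluster updates with axes $e_1$ and $e_2$. The third picks $v$ and $r$ uniformly and moves to $\sigma^{v,r}$ with probability $\frac12\min\{1,e^{H(\sigma^{v,r})-H(\sigma)}\}$. The chain is reversible and positive semidefinite. Its Dirichlet form is at least
\[
\tfrac13(\cE_{e_1}+\cE_{e_2})+\frac1{12en}\sum_v\cR_v .
\]
By Lemma~\ref{lem:moves}, it mixes from uniform spins within a bound of the same form as in Theorem~\ref{thm:wolff}.

Finite precision causes no difficulty. Run the exact chain and a chain with rounding error $\eta$ per step, using the same randomness. While their discrete decisions agree, the error in each spin grows by $O(\eta)$ per step, since reflections are isometries. The probability of each decision is $O(K)$-Lipschitz in the spins and the axis. So the decisions agree for $t$ steps except with probability $O(t^2n^2K\eta)$, and $O(\log(tnNK/\varepsilon))$ bits of precision suffice. This gives the sampler.

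For $0\le s\le1$, the function $sH$ is again an easy-plane instance. Let $\mu^{(s)}$ be its Gibbs measure and let $q=\lceil K\rceil$. Then
\[
Z=\prod_{i=0}^{q-1}\E_{\mu^{(i/q)}}\bigl[e^{H/q}\bigr].
\]
The integrand is Lipschitz and takes values in $[1/e,e]$. By Hoeffding's inequality, $O(q^2\varepsilon^{-2}\log(2q))$ sufficiently accurate samples per factor estimate all the factors within $1\pm\varepsilon/(4q)$, with probability at least $3/4$.
\end{proof}

\section{Unwindable Constraints and Sharpness}\label{sec:limits}

We end with three observations on the limits of the method. The first explains why we did not wind the colored expansion directly. In that expansion, the weight of a vertex is the spherical moment of the components named by its link ends.

\begin{proposition}
For every $N\ge2$, the vertex constraint of the colored expansion is not windable.
\end{proposition}

\begin{proof}
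Take two ends of color $1$ and two of color $2$, and let $G(z)$ be the moment of the ends selected by $z\in\{0,1\}^4$. Then $G(z)G(\bar z)$ equals $1/(N(N+2))$ at $0000$ and $1111$. It equals $1/N^2$ at $1100$ and $0011$, and it vanishes elsewhere. A 2-decomposition cannot use a pairing that mixes the colors, since flipping one of its pairs would leave the support. The one remaining pairing forces the four nonzero values to be equal, which they are not.
\end{proof}

\begin{proposition}
For fixed $N\ge2$, Wolff's algorithm on a single edge with coupling $J$ has spectral gap $O(J^{-1/3})$ as $J\to\infty$.
\end{proposition}

\begin{proof}
Let $f$ indicate that $\sigma_1\cdot\sigma_2$ exceeds its median. It has variance $1/4$ and can change only when the edge is closed. Except with probability $O(J^{-1/3})$, we have $|\sigma_1\cdot r|\ge J^{-1/3}$ and $|\sigma_1-\sigma_2|\le\frac12J^{-1/3}$. In that case the edge is closed with probability at most $\exp(-J^{1/3})$.
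\end{proof}

Finally, the constant in Theorem~\ref{thm:transverse} is sharp for every $O(N)$ ferromagnet. Take $f=\sum_vy_v^N$, which has mean zero. Integration by parts along the global rotation $\sum_v\Omega_v^{1N}$ gives $h\,\E_{\mu_h}[f^2]=\sum_v\E_{\mu_h}[\sigma_v^1]=\sum_v\E_{\mu_h}[m_v]$, so equality holds.

\appendix
\section*{Appendix}

We prove Theorem~\ref{thm:ising} here. The argument follows~\cite{GJ,Ullrich,FGW} and uses the coupling of Grimmett and Janson~\cite{GrJ}.

\section{From Even Subgraphs to Clusters}

Write $\bar g(\omega)=\E[g\mid\omega]$, $V_g(\omega)=\Var(g\mid\omega)$ and $\cE=\E\,V_g(\omega)$. Opening an edge $e$ conditions the spins on an event of probability $1$ or $1/2$. Hence
\begin{equation}\label{eq:bond}
\bigl(\bar g(\omega+e)-\bar g(\omega)\bigr)^2\le V_g(\omega).
\end{equation}

Let $t_e=\tanh J_e$ and $w(\eta)=\prod_{e\in\eta}t_e$ for $\eta\subseteq E$. Let $\partial\eta$ be the set of vertices of odd degree in $\eta$, and let $Z_0=\sum_{\partial\eta=\emptyset}w(\eta)$. Let $\zeta$ contain each edge $e$ independently with probability $t_e$. For $S\subseteq V$,
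\[
\sum_{\partial\eta=S}w(\eta)\Pr[\eta\cup\zeta=\omega]=\prod_{e\in\omega}t_e\prod_{e\notin\omega}(1-t_e)\cdot\#\{\eta\subseteq\omega:\partial\eta=S\}.
\]
The last count is $0$ or $2^{|\omega|-n+k(\omega)}$, where $k(\omega)$ is the number of clusters. It takes the latter value when $S=\emptyset$. Since $2t_e/(1-t_e)=e^{2J_e}-1$, the right side for $S=\emptyset$ is $Z_0$ times the law of the open graph. For other $S$ it is no larger. Writing $\mathcal N=\{\eta:|\partial\eta|\le2\}$, we obtain
\begin{equation}\label{eq:worm}
\sum_{\eta\in\mathcal N}w(\eta)\le n^2Z_0,\qquad\sum_{\eta\in\mathcal N}w(\eta)\,\E\,V_g(\eta\cup\zeta)\le n^2Z_0\,\cE .
\end{equation}

Draw an even subgraph $\eta$ from $w/Z_0$ and put $\Phi(\eta)=\E_\zeta\,\bar g(\eta\cup\zeta)$. Then
\[
\Var\,g=\cE+\E_\eta\Var_\zeta\,\bar g(\eta\cup\zeta)+\Var\,\Phi .
\]
By the Efron--Stein inequality and \eqref{eq:bond}, the middle term is at most $\sum_et_e\,\E[\mathbf 1_{e\notin\eta\cup\zeta}V_g(\eta\cup\zeta)]\le m\cE$.

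\section{The Congestion Bound}

It remains to bound $\Var\,\Phi$. By \eqref{eq:bond}, $(\Phi(B+e)-\Phi(B))^2\le\E\,V_g(B\cup\zeta)$ whenever $e\notin B$.

For each even subgraph, fix a decomposition into cycles and an order of its edges that runs around the cycles in turn. Join even subgraphs $\eta,\eta'$ by toggling the edges of $D=\eta\triangle\eta'$ in the order fixed for $D$. Every set $B$ on this path lies in $\mathcal N$. So does $B'=B\triangle D$, and $w(B)w(B')=w(\eta)w(\eta')$. The sets $B,B'$ and the next edge $e$ determine $\eta$ and $\eta'$. If the step removes $e$, we use $w(B)\le w(B-e)$. Paths have length at most $m$, so Cauchy--Schwarz gives
\[
2Z_0^2\,\Var\,\Phi\le m\sum_{B'\in\mathcal N}w(B')\cdot2m\sum_{B\in\mathcal N}w(B)\,\E\,V_g(B\cup\zeta).
\]
By \eqref{eq:worm}, $\Var\,\Phi\le m^2n^4\,\cE$. This proves Theorem~\ref{thm:ising}. \qed

\end{document}
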